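\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\qed}{\hfill$\blacksquare$}
\newcommand{\head}[1]{\par\bigskip\noindent\textbf{#1}\par\medskip}
\newcommand{\stat}[2]{\par\medskip\noindent\textbf{#1}.--- {\itshape #2}\par\medskip}
\newcommand{\para}[1]{\par\medskip\noindent(\textbf{#1})\ }
\newcommand{\proof}{\noindent\textit{Proof}.--- }

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large\textbf{Fano foliations of rank two}}

\head{Introduction}

Let $X$ be a complex projective manifold of dimension $n\ge3$. A \emph{foliation} on $X$ is a saturated subsheaf $\cF\subset T_X$ closed under the Lie bracket. It is \emph{Fano} if $L=\det\cF$ is ample.

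By a theorem of Wahl \cite{Wa}, only $\PP^n$ carries a Fano foliation of rank one. Druel \cite{Dr04} proved this geometrically, by studying the variety of leaves. We determine what happens in rank two.

If $\cF$ has rank two and is an ample vector bundle \cite{AW}, or has divisible determinant \cite{ADK}, then again $X\simeq\PP^n$. The other Fano foliations of rank two are the del Pezzo foliations of rank two of Araujo and Druel, who posed the problem of classifying del Pezzo foliations \cite{AD13}. They proved that the leaves are algebraic when $X\not\simeq\PP^n$. Assuming that $\cF$ is log canonical and locally free along a general leaf, they solved the problem for $\rho(X)\ge2$. For $\rho(X)=1$ they solved it in rank at least three, under the same assumptions, and obtained a partial result in rank two (\emph{see} \cite{AD13}, \cite{AD16} and also \cite{Fi}). Codimension one, and so the case $n=3$, is treated in \cite{LPT} and \cite{AD14}. Rank two is special: there are examples on Grassmannians \cite{AD13} and on horospherical varieties \cite{Ka}, and they are not log canonical. We show, with no assumption on singularities, that the known examples are the only ones.

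\stat{Theorem}{Let $X$ be a complex projective manifold of dimension $n\ge3$ and Picard number one, and let $\cF$ be a Fano foliation of rank two on $X$. Then $X$ is a projective space or a quadric, or $(X,\cF)$ is one of the following pairs, constructed in Example 1.5.
\begin{center}\upshape
\begin{tabular}{llcc}
type & $X$ & dimension & index\\ \hline
$A_r$, $r\ge3$ & Grassmannian $\mathrm{Gr}(2,r+2)$ & $2r$ & $r+2$\\
$B_r$, $r\ge3$ & horospherical variety $(B_r,\omega_{r-1},\omega_r)$ & $r(r+3)/2$ & $r+2$\\
$C_r$, $r\ge2$ & odd symplectic Grassmannian $\mathrm{IG}(2,2r+1)$ & $4r-3$ & $2r$\\
$G_2$ & horospherical variety $(G_2,\omega_2,\omega_1)$ & $7$ & $4$
\end{tabular}
\end{center}
Conversely, all these manifolds carry a Fano foliation of rank two.}

The proof has three parts. The leaves meeting a minimal rational curve sweep out a quadric threefold, and this reduces us to the case where the leaves are planes, each with a distinguished line. A study of focal points then shows that, unless $X$ is a quadric, these lines form a compact manifold with two projective bundle structures. Finally we prove that this manifold is homogeneous. Occhetta, Romano and Sol\'a Conde \cite{ORS} proved this when the two structures are mutually uniform. We obtain uniformity from a dynamical argument on a polynomial model of the cohomology ring.

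Kanemitsu \cite{Ka} disproved the conjecture that Fano manifolds of Picard number one have semistable tangent bundle. The varieties of type $B_r$, $r\ge4$, are among his counterexamples. The theorem characterizes them.

\stat{Corollary}{Let $X$ be a Fano manifold of Picard number one. If $T_X$ is not semistable and its maximal destabilizing subsheaf has rank two, then $X$ is the variety of type $B_r$ for some $r\ge4$.}

Our last statement concerns arbitrary Picard number.

\stat{Proposition}{Let $\cF$ be a Fano foliation of rank two on a complex projective manifold $X$ of dimension $\ge3$. There are a dense open subset $X^\circ\subset X$ and a smooth proper morphism $X^\circ\to T$ such that either the fibres are projective spaces of positive dimension, or $\cF$ is tangent to the fibres and they satisfy the conclusion of the theorem.}

\head{1. Foliations}

\para{1.1} Projective bundles parametrize quotients. We often write line bundles additively and omit pull-backs. Restriction to a rational curve means pull-back to its normalization. A \emph{line} is a rational curve of $L$-degree one. A manifold is a \emph{generic projective bundle} if a dense open subset of it is a $\PP^d$-bundle with $d\ge1$. In Picard number one, only projective space has this property.

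\para{1.2} Let $\cF$ be a Fano foliation of rank two on $X\not\simeq\PP^n$. Its leaves are algebraic, and the general one is rationally connected (\cite{ADK}, Theorem 1.1, and \cite{AD13}, Theorem 1.1). Let $\bar B$ be the normalization of the variety of leaves in $\mathrm{Chow}(X)$, and let $p:U\to\bar B$ be the normalized universal cycle. The morphism $e:U\to X$ is birational, and $U\to X\times\bar B$ is finite.

The section of $\wedge^2T_X\otimes L^{-1}$ defining $\cF$ lifts to a vertical twisted bivector field $\theta$ on $U$. It also lifts to the normalized base change of $U$ to a curve through a general point of $\bar B$ (\cite{AD13}, Remark 3.8; \cite{AD16}, \S3.2). The divisor of zeros $\Delta$ of $\theta$ is $e$-exceptional. On a general fibre $S$ of $p$ we have $K_S+\Delta_S\sim-L$.

If $(S,\Delta_S)$ is log canonical, it has a log canonical centre whose image in $X$ does not depend on $S$ (\cite{AD16}, Proposition 1.5). It follows that $\Delta_S\neq0$. Otherwise $S$ would be a rational Gorenstein del Pezzo surface, hence would have canonical singularities \cite{HW} and no such centre. By \cite{Na}, Theorem 4.8, $S$ is then a plane, a Hirzebruch surface or a cone over a rational normal curve, and it is covered by lines unless $(S,L)\simeq(\PP^2,\cO(2))$.

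\para{1.3} Let $V$ be a component of the space of rational curves on a polarized manifold $(X,L)$, dominating $X$ and of minimal degree for this property (\emph{see} \cite{Ko}, \cite{Ar}). For general $x\in X$, the normalized space $V_x$ of members through $x$ is smooth and projective, of dimension $d=-K_X\cdot C-2$, where $C\in V$. A general member $C$ avoids any given closed subset of codimension two, and
$$T_X|_C\simeq\cO(2)\oplus\cO(1)^{d}\oplus\cO^{n-d-1}.$$
We write $T_C^+$ for the ample part. If $\rho(X)=1$, a rational map on $X$ which is constant on the general member of $V$ is constant.

\stat{Lemma 1.4 (Araujo)}{If a nonzero subsheaf $\mathcal D\subset T_X$ satisfies $\mathcal D|_C\subset T_C^+$ for general $C\in V$, then $X$ is a generic projective bundle, and the general members of $V$ are lines in the fibres.}

\proof This is the argument of \cite{ADK}, Proposition 2.7. The spaces $T^+_C$ give the tangent spaces of the variety of minimal rational tangents at $x$. So each component of this variety is a cone whose vertex contains the directions of $\mathcal D_x$. Its normalization is smooth, so it is linear (\cite{Ar}, Lemmas 4.2 and 4.3). Linear components are disjoint (\cite{Hw}, Proposition 2.2), so there is only one, and \cite{Ar}, Theorem 3.1, applies.\qed

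\par\medskip\noindent\textbf{Example 1.5}.--- Denote rational homogeneous varieties by their marked Dynkin diagrams, and consider the following projections $p:E\to B$ and $q:E\to Z$.
\begin{center}
\begin{tabular}{llll}
$E$ & $B$ & $Z$ & $m$\\ \hline
$A_r(1,2)$ & $A_r(2)$ & $\PP^r$ & $r-1$\\
$B_r(r-1,r)$ & $B_r(r-1)$ & $B_r(r)$ & $r-1$\\
$C_r(1,2)$ & $C_r(2)$ & $\PP^{2r-1}$ & $2r-3$\\
$G_2(1,2)$ & $G_2(2)$ & $Q^5$ & $1$
\end{tabular}
\end{center}
Here $p$ is a $\PP^1$-bundle and $q$ is a $\PP^m$-bundle. Let $M$ and $L$ be the ample generators on $B$ and $Z$. Then $T_{E/B}=2L-M$, so $\cE=p_*L$ has determinant $M$.

In $U=\PP_B(\cE\oplus M)$, the divisor $E=\PP_B(\cE)$ has normal bundle $L-M$. The tautological bundle therefore defines the blow-down of $E$ along $q$, onto a projective manifold $X$ with $\rho(X)=1$ and $-K_X=(m+3)L$. Since $\det T_{U/B}=L+2E$, the fibres of $U\to B$ define a foliation on $X$ with determinant $L$. These are the pairs of the theorem (\emph{see} \cite{Pa}, \cite{Ka}). Type $A_2$ gives $Q^4$, and type $B_2$ is type $C_2$.

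On $\PP^n$ and on $Q^n\subset\PP^{n+1}$, a general linear projection to $\PP^{n-2}$ defines a Fano foliation of rank two.

\head{2. Foliations on threefolds}

In this section $\rho(X)$ is arbitrary. For a general $C\in V$, let $Y_1\to\PP^1$ be the normalization of the main component of the pull-back of $U$ by $C\to\bar B$. Let $Y_1\to Y\to X$ be the Stein factorization.

\stat{Proposition 2.1}{Let $\cF$ be a Fano foliation of rank two on $X$, and assume that $X$ is not a generic projective bundle. Then $C$ is a line,
$$(T_X/\cF)|_C\simeq\cO(2)\oplus\cO(1)^{d-1}\oplus\cO^{n-d-2},$$
and $(Y,L)$ is a quadric threefold of rank $5$ or $4$. One of the following holds.
\begin{enumerate}
\item[\upshape(a)] The leaves in $Y$ form a pencil of hyperplane sections, and the curve $e(\Delta_S)$ is the same for all general members $S$ of this pencil.
\item[\upshape(b)] $Y$ has rank $4$, the leaves form one of its pencils of planes, and $C$ lies in a plane of the other. We have $(S,\Delta_S)=(\PP^2,2\ell)$, where $\ell$ is a line through the vertex of $Y$. As $C$ varies in $V_x$, the vertex describes a dense subset of $\ell$.
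\end{enumerate}}

\proof By Lemma 1.4, the subbundle $\cF|_C$ is not contained in $T_C^+$. So it has a trivial quotient and is $\cO(2)\oplus\cO$ or $\cO(1)\oplus\cO$. In the first case $C$ lies in a general leaf $S$ and misses $\Delta_S$. Then $S$ is not a plane, so it is covered by lines, against the minimality of $L\cdot C=2$.

Hence $\cF|_C\simeq\cO(1)\oplus\cO$. The first summand maps nontrivially to $\cO(1)^d$, and the second to the trivial quotient of $T_X|_C$. This gives the splitting of $(T_X/\cF)|_C$ and shows that $C$ is nowhere tangent to $\cF$. Near its section $C$, the threefold $Y_1$ is thus the smooth union of the local leaves through $C$, and it is immersed in $X$. So $Y_1\to Y$ is birational and is an isomorphism near $C$. The normal bundle of $C$ in $Y$ is $\cO(1)\oplus\cO$, and $-K_Y\cdot C=3$.

In particular $K+2L$ is not pseudo-effective on a resolution of $Y$. A quasi-polarized threefold with this property is birationally equivalent to $\PP^3$, a quadric, the cone over the Veronese surface, or a scroll over a curve (\cite{Fu}, \S4; \cite{Ho}, Proposition 1.3). The first and third are excluded by $-K_Y\cdot C=3$. As $Y$ is normal and rationally connected and $L$ is ample, $Y$ is a smooth quadric or a rational normal scroll of type $w_1\ge w_2\ge w_3\ge0$ and degree $w=\sum w_i\ge2$.

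The leaves map finitely and birationally onto the members $S'$ of a pencil on $Y$, with $S'\cdot C=1$. On a smooth quadric they are hyperplane sections. Suppose that $Y$ is a scroll, with planes $\Pi$. We have $w_2>0$, since otherwise $L\sim w\Pi$ and $L\cdot C\ne1$. From $-K_Y\sim3L+(2-w)\Pi$ we get $\Pi\cdot C=0$ if $w\ge3$. If $w=2$ there are two pencils of planes, and we choose the one with $\Pi\cdot C=0$. So $C$ lies in a plane $\Pi$, the bundle $T_\Pi|_C$ maps into $T_C^+$, and $S'\sim L-u\Pi$ for an integer $u$. Since $S'$ is irreducible and moves, $u\le w_2$.

The lines $\Pi\cap S'$ cover $S$. If they were the leaves of a foliation of rank one on $X$, Lemma 1.4 would give a contradiction. So either $S$ is a plane, or $S$ is a smooth quadric whose rulings are exchanged by monodromy. We have $L^2\cdot S=w-u\ge w_1+w_3$. If $S$ is a plane, the type is therefore $(1,1,0)$.

Suppose that $S$ is a smooth quadric and $w\ge3$. Then $u>0$. If $w_3=0$, all the lines $\Pi\cap S'$ pass through the vertex of $Y$, which is impossible for a ruling of $S$. So the type is $(1,1,1)$, that is, $Y=\PP^1\times\PP^2$ and $S'$ is the product of $\PP^1$ with a line. The divisor $\Delta_S$ has bidegree $(1,1)$, so $(S,\Delta_S)$ is log canonical and the leaves have a common point. Both rulings belong to $V$. Thus $X$ is connected by chains of members of $V$, hence is a Fano manifold with $\rho(X)=1$, and is simply connected. The directions of the rulings define an irreducible double cover of $X$, which must have an ample branch divisor. But the two directions are distinct at every point of $C\subset Y$, a contradiction.

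So $Y$ is a quadric of rank at least $4$, and the $S'$ are hyperplane sections or planes. The pencil has no multiple component, so the divisor of zeros $\Delta_Y$ of the bivector field on $Y$ has class $-K_Y-2S'-L$.

\medskip\noindent\emph{First case: $S'\sim L$}.--- Then $\Delta_Y=0$, so $\Delta_S$ is supported on the base conic of the pencil. This gives (a).

\medskip\noindent\emph{Second case: $S'\sim L-\Pi$}.--- Then $\Delta_Y$ is a sum of two planes $\Pi$, and $\Delta_S$ is a sum of two lines through the vertex. Each component of $V_x$ contains a general $C$, hence also the line $\Pi\cap S'$ through $x$. The lines of $S$ through $x$ form a connected family and $V_x$ is smooth, so $V_x$ is irreducible. If the vertex did not vary with $C\in V_x$, the line joining it to $x$ would define a subsheaf of rank one of $T_X$ tangent to $\Pi$ along $C$, against Lemma 1.4. So the vertex varies. In particular the two lines coincide, which gives (b).\qed

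\head{3. Projective bundles}

\para{3.1} Let $E$ be a smooth quasi-projective variety with two projective bundle structures $p:E\to B$ and $q:E\to Z$. A \emph{chain} is a sequence $x_0,\dots,x_{2k}$ in $E$ with $p(x_0)=p(x_1)$, $q(x_1)=q(x_2)$, and so on. Two points are \emph{equivalent} if a chain joins them.

The chains of given length and origin $x_0$ form an iterated projective bundle. Their endpoints form an irreducible projective variety, which is the whole class of $x_0$ once $k\ge\dim E$. Sending a general point to its class defines a rational map from $E$ to a Chow variety, constant on the fibres of $p$ and $q$.

\stat{Proposition 3.2}{Assume that $E$ is projective, that $\rho(E)=2$, and that all points of $E$ are equivalent. Assume that $E=\PP_B(\cE)=\PP_Z(\cN)$, with $\cE$ of rank $2$ and $\cN$ of rank $m+1\ge2$. Assume finally that the tautological bundle $L$ of $\cE$ comes from an ample bundle on $Z$, and that the tautological bundle $M$ of $\cN$ comes from the ample bundle $\det\cE$ on $B$. Then $(E,p,q)$ is as in Example 1.5.}

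We have $-K_E\equiv2L+(m+1)M$, so $E$ is Fano and $b_2(B)=b_2(Z)=1$. Write $c_1(\cN)=cL$. The fibres $\ell$ of $p$ map to lines of $Z$, and $-K_Z\cdot\ell=c+2$.

A cohomology class of positive degree which comes from both $B$ and $Z$ is zero. Indeed, on the manifold of chains with origin $x_0$, its pull-backs by the successive points agree. The first is zero, and the last map is surjective, hence injective on cohomology. So $p_*q^*:H^4(Z,\CC)\to H^2(B,\CC)$ is injective, and
$$H^4(Z,\CC)=\CC L^2.$$
Define $\delta$ by $2\ch_2(\cN\otimes L^{-2})=\delta L^2$.

\stat{Lemma 3.3}{If $m\ge2$ and $c\ge2m+2$, then $c=2m+2$ and $\delta=0$.}

\proof Suppose not, so that
$$\lambda^2:=1+2\Big(\frac{c}{m+1}-2\Big)+\frac{|\delta|}{m+1}>1.$$
We show that $L$ is then not nilpotent. Let $H_E$, $H_B$, $H_Z$ be the even complex cohomology rings, graded by half the degree.

\medskip\noindent\emph{A polynomial model}.--- Choose homogeneous generators $y_1,\dots,y_s$ of $H_Z$ over $\CC[L]$, of degrees $d_i\ge3$. Write $y_i=u_i+Lv_i$ with $u_i,v_i\in H_B$. By induction on the degree, $H_E$ is generated by $L$, $M$ and the $u_i$. Regard these as independent variables and put
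$$A=\CC[L,M,u_1,\dots,u_s],\qquad A_B=\CC[M,L(M-L),u_1,\dots,u_s].$$
Since $A=A_B\oplus LA_B$ and $H_E=H_B\oplus LH_B$, the ring $A_B$ maps onto $H_B$. Lift $v_i$ to a homogeneous element of $A_B$ and define $y_i=u_i+Lv_i$ in $A$. Then $L,M,y_1,\dots,y_s$ are also coordinates on $\operatorname{Spec}A$. Lift the Grothendieck relation of $\cN$ to a homogeneous element
$$f=M^{m+1}-cLM^m+c'L^2M^{m-1}-\cdots\in\CC[L,y_1,\dots,y_s][M],$$
and put $A_Z=\CC[L,y_1,\dots,y_s,f]$. The elements $1,M,\dots,M^m$ form a basis of $A$ over $A_Z$ and of $H_E$ over $H_Z$.

Call a homogeneous ideal of $A$ \emph{admissible} if it can be generated by elements of $A_B$, and also by elements of $A_Z$. The two bases show that the kernel $I$ of $A\to H_E$ is admissible. Choose an admissible ideal $\mathfrak a\subset I$, maximal among those modulo which $L$ is not nilpotent. Then $\mathfrak a\ne I$. Let $h\in I\smallsetminus\mathfrak a$ be homogeneous of least degree. By minimality, $h$ is congruent modulo $\mathfrak a$ to an element of $A_B$, and also to an element of $A_Z$. So $\mathfrak a+(h)$ is admissible. To reach a contradiction it suffices to find a point of the zero set $\mathcal X$ of $\mathfrak a$ at which $h=0$ and $L=1$.

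\medskip\noindent\emph{An expanding orbit}.--- The following two moves preserve $\mathcal X$ and the function $h$ on it.
\begin{enumerate}
\item[(i)] Keep $L$, the $y_i$ and the value of $f$, and replace $M$ by any of the $m+1$ possible values $M_0,\dots,M_m$.
\item[(ii)] Keep $M$ and the $u_i$, and replace $L$ by $L'=M-L$. This adds $(L'-L)v_i$ to $y_i$.
\end{enumerate}
As $m\ge2$, we have $\sum M_j=cL$ and $\sum(M_j-2L)^2=\delta L^2$, whatever the value of $f$. Expanding $|L+(M_j-2L)|^2$ gives
$$\frac1{m+1}\sum_j|M_j-L|^2\ \ge\ \lambda^2|L|^2.$$
Start from a point of $\mathcal X$ where $L\neq0$, and repeatedly apply a suitable move (i) followed by (ii). We get points $x_k\in\mathcal X$ whose coordinates $L_k$ satisfy $|L_{k+1}|\ge\lambda|L_k|$, and $M(x_{k+1})=L_k+L_{k+1}$.

We claim that $y_i(x_k)=O(|L_k|^{d_i})$. The polynomial $v_i$ has degree $d_i-1$ in $L$, $M$ and the $y_j$ of smaller degree. By induction on $d_i$, we get $y_i(x_{k+1})-y_i(x_k)=O(|L_{k+1}|^{d_i})$, and the claim follows by summing a geometric series.

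Now rescale $x_k$ by $L_k^{-1}$, using the grading. The rescaled points lie in $\mathcal X$, are bounded, and have $L=1$. On them $h$ tends to zero, since $h(x_k)$ is constant. An accumulation point is the point we wanted.\qed

\para{3.4} Put $J=q_*p^*\cE$. The sequence $0\to M\otimes L^{-1}\to p^*\cE\to L\to0$ gives
$$0\longrightarrow\cN\otimes L^{-1}\longrightarrow J\longrightarrow L\longrightarrow0.$$
So $J$ has rank $m+2$, and $c_1(J)=kL$ with $k=c-m$. The surjection $q^*J\to p^*\cE$ defines a birational morphism $E\times_BE\to R:=\PP_Z(J)$. Its nontrivial fibres are the fibres of $q$ in the diagonal, so the exchange of factors descends to $R$. Thus $R$ has two projections $r_1,r_2$ to $Z$. Each identifies it with $\PP_Z(J)$, the tautological bundle being the pull-back of $L$ by the other.

In particular $J$ is nef. On a fibre $\ell$ of $p$ it has the quotient $p^*\cE|_\ell\simeq\cO^2$, and therefore
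$$J|_\ell\simeq\cO^2\oplus\bigoplus_{i=1}^m\cO(a_i-1),\qquad
\cN|_\ell\simeq\cO\oplus\bigoplus_{i=1}^m\cO(a_i),\qquad a_i\ge1,\quad\sum a_i=c.$$
Let $V^Z$ be the component of the space of lines of $Z$ containing the curves $\ell$. For general $z$, the manifold $V^Z_z$ has dimension $c$. It is irreducible, because monodromy permutes its components transitively and fixes the one containing the curves $\ell$ through $z$.

\stat{Lemma 3.5}{If $m\ge2$, then $c\le2m+1$.}

\proof Otherwise Lemma 3.3 gives $c=2m+2$, and both $c_1$ and $\ch_2$ of $J\otimes L^{-1}$ vanish. A line through $z$ on which $J$ has a trivial summand lifts to a line in a fibre of $r_2$ meeting $r_1^{-1}(z)$. Such lines depend on at most $(m+1)+m<c$ parameters. Hence $J$ restricts to $\cO(1)^{m+2}$ on the general member of $V^Z_z$.

Take a complete curve in $V^Z_z$ joining a general member to some $\ell$, and let $F$ be the corresponding ruled surface. By Riemann--Roch, $\chi(F,J\otimes L^{-2})=(m+2)\chi(F,L^{-1})=0$. But the direct image of $J\otimes L^{-2}$ on the curve is zero, and its first higher direct image is a nonzero torsion sheaf. So this Euler characteristic is negative, a contradiction.\qed

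\stat{Lemma 3.6}{If $m\ge2$ and $a_i=1$ for some $i$ and some $\ell$, then $c\le m+1$.}

\proof The quotient $J|_\ell\to\cO^3$ gives a morphism $\ell\times\PP^2\to R$. Its compositions with $r_1$ and $r_2$ factor through $\ell$ and $\PP^2$, and they pull $L$ back to the hyperplane classes $x$ and $y$. The two Euler sequences give
$$r_1^*\ch T_Z+r_1^*\ch(J^*)\,e^y=r_2^*\ch T_Z+r_2^*\ch(J^*)\,e^x.$$
(A similar comparison is used in \cite{Fe}, for varieties with dual defect.) Write $\ch_2T_Z=\varepsilon L^2$ and $\ch_2J=\varepsilon'L^2$. The coefficients of $y^2$ and $xy^2$ give $\varepsilon+\varepsilon'=(m+2)/2$ and $\varepsilon'=-k/2$. So $\varepsilon=(c+2)/2$.

Let $H$ be the polarization of $V^Z_z$ given by the tangent map. By \cite{AC}, Proposition 1.3 (\emph{see} also \cite{Dr06}),
$$c_1(V^Z_z)=(\varepsilon+c/2)H=(c+1)H.$$
By \cite{KO}, $(V^Z_z,H)\simeq(\PP^c,\cO(1))$. The variety of minimal rational tangents of $Z$ is thus a linear space. It defines a subsheaf of $T_Z$ to which Lemma 1.4 applies, so $(Z,L)\simeq(\PP^{c+1},\cO(1))$.

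Now $r_2$ embeds the fibres of $r_1$ linearly. So $J$ is the quotient of $H^0(Z,L)\otimes\cO_Z$ by a subbundle $K$ of rank $k$, and $R\subset Z\times Z$ has normal bundle $r_1^*K^*\otimes r_2^*L$. Restricting to a fibre of $r_2$ shows that $K^*\simeq\cO(1)^k$ on a linear space $\PP^{m+1}\subset Z$. Since $k\le m+1$ by Lemma 3.5, the total Chern class of $K$ is $(1-L)^k$. If $k>0$, it follows that $c_{c+1}(J)\neq0$, and so $c+1\le m+2$.\qed

\medskip\noindent\textit{Proof of Proposition 3.2}.--- The splitting type of $\cN|_\ell$ does not depend on $\ell$. This is clear if $m=1$. If Lemma 3.6 applies, then $(a_i)$ is $(1,\dots,1)$ or $(1,\dots,1,2)$ on every $\ell$, according to $c$. Otherwise all the $a_i$ are at least $2$ on every $\ell$, and by Lemma 3.5 $(a_i)$ is $(2,\dots,2)$ or $(2,\dots,2,3)$, according to $c$. On a line in a fibre of $q$, the bundle $\cE$ is nef of degree one, so it is $\cO\oplus\cO(1)$.

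The two structures are therefore mutually uniform, and $E$ is rational homogeneous by the main theorem of \cite{ORS}. In the list of \cite{ORS}, Remark 3.3, we keep the cases where $p$ is a $\PP^1$-bundle and $T_{E/B}=2L-M$ has degree $-1$ on the lines in the fibres of $q$. This degree is a Cartan integer, and the cases are those of Example 1.5.\qed

\head{4. Proof of the results}

\para{4.1} Let $(X,\cF)$ be as in the theorem, and assume that $X$ is neither a projective space nor a quadric. Proposition 2.1 applies. In particular $L$ generates $\operatorname{Pic}(X)$, and $-K_X\cdot C<n$ by \cite{KO}.

In case (a), the rational map $x\mapsto e(\Delta_S)$ is constant by (1.3). The lines in the leaves then form a covering family of dimension $n-1$, all meeting a fixed curve. A general one moves in a family of dimension at least $n-2$ with a point fixed, so its anticanonical degree is at least $n$. This is excluded, and we are in case (b).

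\para{4.2}\emph{The variety of leaves}.--- The morphism $p$ is equidimensional and its general polarized fibre is $(\PP^2,\cO(1))$. Hence $U=\PP_{\bar B}(\cG)$, with tautological bundle $L$ (\cite{AD14}, Proposition 4.10). The bundle $\cG$ is nef. Its determinant is ample, since a multiple of it is the Chow polarization. We have
$$\theta\in H^0(\bar B,S^2\cG\otimes\det\cG^{-1}),\qquad\Delta\sim2L-\det\cG.$$
A curve contracted by $e$ is negative on $\Delta$, so lies in it. Thus $e$ identifies $U\smallsetminus\Delta$ with an open subset of $X$ whose complement has codimension at least two.

The quadratic form $\theta$ has rank at most one everywhere. Let $B\subset\bar B$ be the open set where it is nonzero. As $U\smallsetminus\Delta$ is an affine plane bundle over $B$, the variety $B$ is smooth. Over $B$, the form $\theta$ defines a line subbundle $M\subset\cG$ with $M^2\simeq\det\cG$. Put $\cE=\cG/M$ and $E=\PP_B(\cE)$. Then, over $B$,
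$$\Delta=2E,\qquad E\sim L-M,\qquad\det\cE=M,\qquad T_{E/B}=2L-M.$$
Write $\ell_b\subset S_b$ for the fibres of $E$ and $U$ over $b\in B$. We shall prove that $B=\bar B$.

On a general $C\in V$ we have $\cG|_C\simeq\cO\oplus\cO(1)^2$ and $\cE|_C\simeq\cO\oplus\cO(1)$. The vertex of $Y$ gives a complete rational curve $\Gamma\subset E$ over $p(C)$, contracted by $e$, with $M\cdot\Gamma=1$. By (b), the curves $\Gamma$ dominate $E$. We also note that
\begin{equation}\label{fin}
\PP(\cE|_\Gamma)\longrightarrow X\quad\text{is generically finite.}
\end{equation}

\para{4.3}\emph{The exceptional divisor}.--- Let $m\ge1$ be the dimension of a general fibre of $e|_E$, and write $K_U=e^*K_X+aE$ over $B$. The corank of $de$ along $E$ is at least $m$, so $a\ge m$.

Computing on a line of $S_b$ gives $-K_X\cdot C=a+3$. By Proposition 2.1, the ample part of $T_B|_\Gamma$ is $\cO(2)\oplus\cO(1)^a$ and the rest is trivial. So $\deg T_E|_\Gamma=a+1$. The kernel of the map from $T_E|_\Gamma$ to the trivial bundle $e^*T_X|_\Gamma$ has rank $m$ and degree at least $a+1$. It injects into $T_B|_\Gamma$, because $e$ is finite on the lines $\ell_b$, so its degree is at most $m+1$. Hence
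$$a=m,\qquad -K_X=(m+3)L.$$

Over $B$, the cokernel of $de:T_U\to e^*T_X$ has projective dimension one. At the generic point of $E$ it has length $m$ and needs $m$ generators, so it is killed by the ideal of $E$ there. Having no embedded point, it is an $\cO_E$-module. It has maximal depth on the smooth variety $E$, so it is locally free of rank $m$. The kernel of $de$ along $E$ is therefore a subbundle of rank $m$. It lies in $T_E$ generically, hence everywhere.

So $e|_E$ has constant rank. It factors as a smooth surjection $q:E\to Z$ followed by an immersion $Z\to X$ (possibly not injective), where $Z$ is a smooth open subset of the normalization of $\overline{e(E)}$. Let $N$ be the normal bundle of this immersion. The differential embeds $\cO_E(E)$ as a subbundle of $q^*N$, which defines a morphism
$$E\longrightarrow P:=\PP_Z(\cN),\qquad\cN=N^*\otimes L.$$
Locally, $e$ lifts to the blow-up of $X$ along a branch of $Z$, and the lift is \'etale because both discrepancies are $m$. So $E\to P$ is \'etale. It is birational since $e$ is, hence it is an open immersion. The tautological bundle of $P$ extends $M$.

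Put $\Sigma=P\smallsetminus E$. It contains no fibre $P_z$. It has codimension at least two, since a horizontal divisor would meet $\Gamma$. We shall prove that it is empty.

\stat{Lemma 4.4}{Let $\Lambda\subset P_z$ be a line of this projective space which meets both $E$ and $\Sigma$. Extend $p$ to a morphism $\Lambda\to\bar B$. Then $\cG|_\Lambda\simeq\cO^2\oplus\cO(j)$ with $j>0$, and the lines $\ell_b$ parametrized by $\Lambda\cap E$ are the fibres of $\PP(\cO^2)=\ell\times\Lambda$. In particular they all have the same image in $Z$.}

\proof Sections of powers of $\det\cG$ give sections of powers of $M^2$ on $E$, and these extend to $P$. So $\deg\cG|_\Lambda\le2$. This degree is positive, as $\Lambda\to\bar B$ is not constant. The bundle $\cG|_\Lambda$ is nef and has a trivial quotient, given by $z$.

If it were $\cO\oplus\cO(1)^2$, then $\theta|_\Lambda$ would be a nonzero section of the trivial bundle $S^2(\cO(1)^2)\otimes\cO(-2)$. It would not vanish, and $\Lambda$ would lie in $E$. So $\cG|_\Lambda\simeq\cO^2\oplus\cO(j)$. Every section of $S^2\cG|_\Lambda\otimes\cO(-j)$ is divisible by the linear form corresponding to $\cO(j)$. Having rank one, $\theta$ is a multiple of its square.\qed

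\stat{Lemma 4.5}{For every $z\in Z$, the set $\Sigma\cap P_z$ contains no hypersurface of $P_z$.}

\proof The degree of $T_{E/Z}$ on $\ell_b$ does not depend on $b\in B$. For general $b$, the bundle $T_{E/Z}|_{\ell_b}$ injects into $T_bB\otimes\cO$, so this degree is at most zero. If it were zero, the image would be a constant subbundle. It would contain the tangent direction of $p(\Gamma)$ at every point of $\ell_b$, contradicting (\ref{fin}). So the degree is negative.

Suppose that $\Sigma\cap P_z$ contains a hypersurface, and pick $u\in E\cap P_z$, over $b\in B$. Every line $\Lambda\subset P_z$ through $u$ meets $\Sigma$. The map $\ell\times(\Lambda\cap E)\to E$ of Lemma 4.4 gives a section of $T_{E/Z}|_{\ell_b}$ whose value at $u$ spans $T_u\Lambda$. So this bundle is generically generated by its sections, a contradiction.\qed

\para{4.6}\emph{Focal points}.--- For $u\in\ell_b$, the lines of $S_b$ through $u$ other than $\ell_b$ form an affine line. We obtain a torsor $\mathcal A\to E$ under $T_{E/B}\otimes\cO_E(-E)=q^*L$.

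\stat{Lemma 4.7}{Let $P'$ be the preimage in $P$ of an open subset of $Z$. If $\mathcal A$ has a section over the complement of a closed subset of codimension at least two in $P'$, then $\Sigma\cap P'=\emptyset$.}

\proof The section gives a family of pointed lines in $X$, transverse to $Z$ at the marked point. We first extend this family to $P'$. Pointed lines in $X$ form a projective family. Let $\mu:\hat P\to P'$ be the normalized graph of the classifying map. Over $\hat P$ we have a $\PP^1$-bundle $\cC$, a section $\sigma$ and a morphism $g:\cC\to X$.

The derivative of $g$ along the fibres, taken at $\sigma$ and projected to $N$, lies in the tautological subbundle $\cO(-1)$. Hence $\sigma^*T_{\cC/\hat P}=\mu^*\cO(-1)-D$, with $D$ effective and $\mu$-exceptional. Over a curve contracted by $\mu$, the lines move while $g$ contracts $\sigma$. So $\sigma$ has negative self-intersection there, and $D$ is positive on the curve. The negativity lemma gives $D=0$. Thus $\mu$ contracts no curve, $\hat P=P'$, and all the lines are transverse to $Z$ along $\sigma$.

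Near $\sigma$, the map $g$ lifts to an \'etale map to the local blow-up of $Z$. Its ramification divisor is therefore $m\sigma+\sigma'$, with $\sigma'$ disjoint from $\sigma$. The degree of $\sigma'$ on a fibre is $(m+3)-2-m=1$, so $\sigma'$ is a reduced section. The kernel of $dg$ along $\sigma'$ is then a line bundle $\mathcal K$ on $P'$, with a map $\mathcal K\to T_{P'}$. We use the following observation.

\begin{quote}
$(*)$ Consider a germ of curve in $P'$ with tangent vector $v\neq0$ at $u$. Suppose that its lines come from lines in a fixed plane $\PP^2\to X$, and that the marked point moves transversally to the line at $u$. Then $\mathcal K_u$ maps isomorphically onto $\CC v$.
\end{quote}

\noindent Indeed, the normal displacement of the line in the plane is a section of $\cO(1)$ which is nonzero at the marked point, so it vanishes at another point. There $dg$ kills a vector lifting $v$, and that point must lie on $\sigma'$.

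Applied to the curves $\ell_b$, $(*)$ shows that $\mathcal K\simeq T_{E/B}$ outside codimension two. So $\mathcal K=2L-M$, and $\mathcal K$ is negative on every curve in a fibre $P_z$.

Suppose that $\Sigma$ meets $P'$, and choose $\Lambda\subset P'$ as in Lemma 4.4. We get a rational map $\varphi:\ell\times\Lambda\dashrightarrow P'$ over $\ell\to Z$. For general $y\in\ell$, it is a morphism near $\{y\}\times\Lambda$, and $\ell\to Z$ is immersive at $y$. Over this neighbourhood, the natural rational map $\varphi^*\cC\dashrightarrow\PP(\cG|_\Lambda)$ is a morphism, because its target is finite over $X\times\Lambda$.

So for every $t\in\Lambda$, the lines parametrized by $\varphi(\cdot,t)$ lie in the plane over $t$. Their marked points move along $\ell$, and they differ from $\ell$ since they are transverse to $Z$. By $(*)$, the pull-back of $\mathcal K$ to $\{y\}\times\Lambda$ is trivialized by $\partial\varphi/\partial y$. But $\varphi(\{y\}\times\Lambda)$ is a curve in a fibre of $P\to Z$, a contradiction.\qed

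\para{4.8}\emph{The set $\Sigma$ is empty}.--- Suppose not. We distinguish two cases.

\medskip\noindent\emph{First case: $\Sigma$ has codimension at least three}.--- Over an affine open subset of $Z$ which trivializes $L$, we have $H^1(P'\smallsetminus\Sigma,\cO)=H^1(P',\cO)=0$. So $\mathcal A$ has a section, and Lemma 4.7 gives $\Sigma=\emptyset$.

\medskip\noindent\emph{Second case: $\Sigma$ has a component of codimension two}.--- By Lemma 4.5 this component dominates $Z$. Let $z\in Z$ be general and choose a splitting $T_zX=N_z\oplus T_zZ$. On $E\cap P_z$, both $T_{E/B}$ and $\cO_E(E)$ are $\cO(-1)$. By Hartogs' theorem, the differentials of the lines $\ell_b$ and of the planes $S_b$ at $z$ define a linear map $\alpha:N_z\to T_zZ$ and a quadratic map $\omega:N_z\to\wedge^2T_zX$, with
$$\omega(v)=v\wedge\alpha(v)+\beta(v),\qquad\beta(v)\in\wedge^2T_zZ,\qquad\alpha\wedge\beta=0.$$

The rank of $\alpha$ is at least two. Otherwise the lines $\ell_b$ would be integral curves of a line field on $Z$, and only one would pass through $z$, against (\ref{fin}). By Lemma 4.4, the direction of $\alpha$ is constant on the line joining a general point of $P_z$ to a point of $\Sigma$. So $\alpha$ vanishes on $\Sigma\cap P_z$. It follows that $\alpha$ has rank two and that $\Sigma\cap P_z$ is the set of lines in $\ker\alpha$. The images $\mathcal D_z$ of the maps $\alpha$ form a plane field on an open subset of $Z$.

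Write $\alpha=\alpha_1e_1+\alpha_2e_2$. The equation $\alpha\wedge\beta=0$ gives $\beta=\gamma\wedge\alpha+\beta_0\,e_1\wedge e_2$, with $\gamma$ linear and $\beta_0$ a quadratic form. After changing the splitting by $\gamma$,
$$\omega(v)=v\wedge\alpha(v)+\beta_0(v)\,e_1\wedge e_2.$$
In particular the tangent planes at $z$ to the $S_b$ lie in $N_z\oplus\mathcal D_z$.

Suppose that $\beta_0$ vanishes on $\ker\alpha$. A further change of splitting then gives $\omega(v)=v\wedge\alpha(v)$, and this linear algebra can be done over a dense open subset of $Z$. The vector $v$ is now tangent to the corresponding plane, so it defines a section of $\mathcal A$. This contradicts Lemma 4.7.

So $\beta_0(v_0)\ne0$ for some $v_0\in\ker\alpha$. We claim that $P_z\dashrightarrow\bar B$ is defined at $[v_0]$. On its normalized graph we have $\det\cG=\cO(2)-D'$ with $D'$ effective. The map $\omega$ factors through $\det T_{U/\bar B}\simeq\det\cG^{-1}$, taken along the section given by $z$, so it vanishes on $D'$. As $\omega(v_0)\neq0$, the fibre over $[v_0]$ misses $D'$. The ample bundle $\det\cG$ is trivial on this fibre, which is therefore a point.

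Let $S_0\subset X$ be the image of the plane corresponding to $[v_0]$. By Lemma 4.4 it contains all the lines $\ell_b$ through $z$, and by (\ref{fin}) they sweep it out. Let $y$ be a general point on a general one of these lines. Again by Lemma 4.4, $T_yS_0$ is a limit of tangent planes at $y$ to planes $S_b$. Hence
$$T_yS_0\subset(N_y\oplus\mathcal D_y)\cap T_yZ=\mathcal D_y.$$
So $\mathcal D$ is a foliation on $Z$ with algebraic leaves, and these contain the lines $\ell_b$. The rational map from $Z$ to its variety of leaves induces one on $B$, and then one on $X$ which is constant on the general $C\in V$. By (1.3) it is constant. So $\dim Z=2$ and $n=m+3=-K_X\cdot C$, which contradicts (4.1).

\para{4.9}\emph{End of the proof of the theorem}.--- Now $E=P$ has two projective bundle structures. The rational map of (3.1) descends to $B$, and induces on $X$ a map which is constant on the general $C\in V$. By (1.3) it is constant. So one equivalence class is dense, and being projective it equals $E$.

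Hence $B=\bar B$, and $E$ is the exceptional locus of $e$. This gives $\rho(U)=2$, $\rho(B)=1$ and $\rho(E)=2$. By Proposition 3.2, $E$ is one of the varieties of Example 1.5. By Kodaira vanishing on the Fano manifold $E$,
$$\operatorname{Ext}^1(\cE,M)=H^1(B,\cE)=H^1(E,L)=0.$$
So $\cG\simeq\cE\oplus M$. As $e$ is the contraction defined by the tautological bundle, $(X,\cF)$ is the pair of Example 1.5. That example also proves the converse.\qed

\para{4.10}\emph{Proof of the corollary}.--- The maximal destabilizing subsheaf $\cF$ has positive slope. The bracket $\wedge^2\cF\to T_X/\cF$ vanishes for reasons of slope, so $\cF$ is a Fano foliation. Projective spaces and quadrics have semistable tangent bundle, so $(X,\cF)$ is in the table of the theorem. There $\det\cF$ generates $\operatorname{Pic}(X)$, and $\cF$ destabilizes exactly when the dimension exceeds twice the index. This happens only in type $B_r$ with $r\ge4$.\qed

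\para{4.11}\emph{Proof of the proposition}.--- Suppose that $X$ is not a generic projective bundle. By Proposition 2.1, $V$ is a family of lines, hence is proper. Let $X^\circ\to T$ be the quotient by chains of members of $V$ (\cite{Ko}, IV.4.16). After shrinking $T$, it is smooth and proper. The quadric $Y$ is connected by deformations of $C$, so $\cF$ is tangent to the general fibre $X_t$, and $\dim X_t\ge3$.

The space $N_1(X_t)$ is generated by the members of $V$ lying in $X_t$ (\cite{Ko}, IV.3.13.3), and each of them deforms in $X_t$ to a general member $C$. Since $\rho(Y)=1$, the class of $C$ in $X_t$ is proportional to $L\cdot S$, which does not depend on the leaf $S\subset X_t$. So $\rho(X_t)=1$, and the theorem applies to the restriction of $\cF$ to $X_t$.\qed

\end{document}
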